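# Hitchin systems in characteristic $p$, Hecke operators and Frobenius splittings

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We define Hecke operators on the nonabelian theta functions of level $(p-1)h^\vee$ of a punctured curve in odd characteristic $p$. We determine their spectrum for every simple, simply connected group and every genus: the joint eigenvalues are exactly the systems of rational Frobenius splittings of the curve, one for each simple root. We then establish the Bethe ansatz in any genus, with multiplicity one. Finally we show that, for curves over $\mathbf F_p$, the eigenfunctions restrict to nonzero automorphic Hecke eigenforms.*

## Introduction.

A. Beilinson and V. Drinfeld quantized Hitchin's system by differential operators at the critical level, whose spectrum consists of opers for the Langlands dual group ([3]). On the punctured line this gives the Gaudin model, with its Bethe ansatz ([13]). B. Enriquez and V. Rubtsov made the operators explicit in genus zero and, for $GL_2$, in genus one, and ended by posing the eigenvalue problem for them ([10]). Over $\mathbf C$ the critical line bundle is negative, so a space of eigenfunctions has to be sought elsewhere. M. Kontsevich ([17]) and P. Etingof, E. Frenkel and D. Kazhdan ([11]) use half-densities over local fields, on which Hecke operators act by integration.

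In this paper we pose and solve the spectral problem in characteristic $p$. There the positive level $(p-1)h^\vee$ is congruent to the critical one. Theta functions of this level replace half-densities, and the Cartier operator replaces the integral. We show that the resulting Hecke operators commute. Their joint eigenvalues are exactly the systems $(b_1,\dots,b_\ell)$ of rational sections of $\Omega^{1-p}$, regular at a fixed puncture, which satisfy $\partial^{p-1}b_i=-1$ (Theorem 1). Such a system defines an oper with regular nilpotent $p$-curvature.

We then prove that every solution of the Bethe equations, on any curve, gives a unique eigenfunction up to a scalar (Theorem 2). Over $\mathbf F_p$, the eigenfunctions can be evaluated at the rational points of the moduli stack. This yields nonzero automorphic forms mod $p$, with explicit eigenvalues for the classical Hecke operators (Theorem 3). So the Bethe ansatz constructs automorphic eigenforms for all our groups, in every genus.

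The closest earlier work is the following. For $SL_2$, the equation $\partial^{p-1}b=-1$ describes the nilpotent indigenous bundles of S. Mochizuki ([21]), as shown by I. Bouw and S. Wewers ([6]). The level $(p-1)h^\vee$ is that of O. Mathieu's affine Steinberg module ([20], [2]). The critical center, the Hitchin operators and the Gaudin model were studied in characteristic $p$ in [8], [4] and [22]. G. Böckle attached algebraic Hecke characters to Drinfeld modular eigenforms ([5]). Among our tools, sect. 2 is modelled on the theorem of H. Andersen and W. Haboush ([1], [15]), and the Bethe vectors on the Wakimoto construction of [13].

## 1. Theta functions and Hecke operators on a punctured curve.

*1.1. The moduli stack.* Let $k$ be an algebraically closed field of characteristic $p>2$. Let $X$ be a smooth connected projective curve of genus $g$ over $k$, let $\infty\in X$, and set $A=\mathcal O(X-\infty)$. Put $\Omega=\Omega^1_X(\infty)$; the residue trivializes its fibre at $\infty$.

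Let $G$ be simple and simply connected, with Borel subgroup $B=TN$, simple roots $\alpha_1,\dots,\alpha_\ell$, fundamental weights $\varpi_i$ and root subgroups $x_\alpha$. Put $\rho=\sum\varpi_i$. Let $\mathcal M$ be the stack of $G$-bundles on $X$ with a $B$-structure at $\infty$. We use the following facts ([9], [12], [16]).

(a) A family of $G$-bundles is trivial on $X-\infty$, étale locally on the base. So $\mathcal M=G(A)\backslash Fl$, where $Fl$ is the affine flag variety.

(b) $Fl$ and the affine Grassmannian are the unions of their Schubert varieties. These are normal and Cohen–Macaulay, and $H^i(\mathcal O)=0$ on them for $i>0$.

(c) Enlarging the Iwahori subgroup gives $\ell+1$ fibrations $\mathcal M\to\mathcal M_j$ with fibre $\mathbf P^1$. The degrees on these fibres identify $\mathrm{Pic}\,\mathcal M$ with $\mathbf Z^{\ell+1}$.

Let $\mathcal L$ be the line bundle with all degrees $1$. It has level $h^\vee$, and $\mathcal L^{-2}=K_{\mathcal M}$. Let $J\subset A$ be a nonzero ideal, whose zeros we call the marked points. A finite-dimensional representation $V$ of the algebraic group $G(A/J)$ defines a vector bundle $\mathcal V$ on $\mathcal M$. Our space of theta functions is
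$$\Theta(V)=H^0(\mathcal M,\mathcal L^{p-1}\otimes\mathcal V^\vee).$$

The characters of $T(A/J)$, in particular the weights of $V$, are divisors $\mu=\sum\mu_xx$ with coefficients in the weight lattice. We write $\mu\le\nu$ if each $\nu_x-\mu_x$ is a sum of positive roots. For a $T$-bundle $L$ we put $\mu(L)=\bigotimes_x\mu_x(L_x)$.

*1.2. The Cartier operator.* For a smooth morphism with relative coordinates $u_1,\dots,u_n$, set
$$C\big(f\,(du_1\wedge\dots\wedge du_n)^{1-p}\big)=(-1)^n\partial_1^{p-1}\cdots\partial_n^{p-1}f.$$
The value at $u=0$ is the coefficient of $\prod u_i^{p-1}$ in $f$. This map $\omega^{1-p}\to\mathcal O$ is independent of the coordinates ([7], 1.3). It is linear over $p$-th powers, transitive, and compatible with base change. If $D$ is a smooth divisor and $s$ is a section of $\omega(D)^{1-p}$, the formula gives
$$C(s)|_D=C(s|_D).\tag{1}$$

A *splitting* will mean a rational section $b$ of $\Omega^{1-p}$, regular at $\infty$, with $C(b)=1$. By (1), it has $b(\infty)=1$.

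*1.3. Hecke operators.* Let $\lambda$ be a dominant cocharacter of $T$, and let $x\ne\infty$. Let $Gr^\lambda_x(P)$ be the smooth variety of modifications $\tilde P$ of $P$ at $x$ of type $\lambda$. Our convention is that $L(-\lambda x)$ has type $\lambda$ relative to $L$. As in [3] and [11], there is an isomorphism, in families over $(X-\infty)\times\mathcal M$,
$$\mathcal L_{\tilde P}^{-1}\simeq\mathcal L_P^{-1}\otimes\omega_{Gr^\lambda}\otimes\Omega_x^{-\langle\rho,\lambda\rangle}.\tag{2}$$

Indeed, the bundles to be compared come from bundles on the orbit $Gr^\lambda$, equivariant under $G[[u]]$ and changes of coordinate. So it suffices to compare their squares at $P=L$, $\tilde P=L(-\lambda x)$. Now $K_{\mathcal M}$ is the determinant of cohomology of the parabolic adjoint bundle. A pair of roots $\pm\alpha$, with $n=\langle\alpha,\lambda\rangle\geq 0$, contributes $\alpha(L_x)^{-2n}\Omega_x^{-n^2}$ to $K_{\tilde P}/K_P$. It contributes $\alpha(L_x)^{-n}\Omega_x^{-n(n-1)/2}$ to $\omega_{Gr^\lambda}$. This gives (2).

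Let $x$ be unmarked and $\psi\in\Theta(V)$. By (2), we can apply $C$ to $\psi$ along $Gr^\lambda_x(P)$. The result is constant there, since the boundary of this orbit has codimension at least $2$ in a normal projective variety. We call it $(H_\lambda(x)\psi)(P)$. So
$$H_\lambda(x)\in\mathrm{End}\,\Theta(V)\otimes\Omega_x^{(p-1)\langle\rho,\lambda\rangle}.$$

*1.4. The results.* Let $b=(b_1,\dots,b_\ell)$ be a system of nonzero rational sections of $\Omega^{1-p}$. Put $b_\lambda=\prod b_i^{\langle\varpi_i,\lambda\rangle}$ and $\operatorname{div}b=\sum\varpi_i\operatorname{div}b_i$. We say that $\psi$ has eigenvalue $b$ if $H_\lambda(x)\psi=b_\lambda(x)^{-1}\psi$ for all $\lambda$ and almost all $x$.

**Theorem 1.** *(i) The space $\Theta(V)$ is finite-dimensional. One can scale (2), independently of $V$, so that $H_\lambda(x)$ extends to $x=\infty$ with value the identity. Then the $H_\lambda(x)$ commute, and $H_{\lambda_1}(x)H_{\lambda_2}(x)=H_{\lambda_1+\lambda_2}(x)$. So every joint eigenvector has an eigenvalue $b$, with $b_i(\infty)=1$.*

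*(ii) A system $b$ is an eigenvalue on some $\Theta(V)$ if and only if every $b_i$ is a splitting.*

We say that $V$ has *highest weight* $\mu=\sum\mu_zz$ if $V=\bigotimes_zV_z$, where $V_z$ is a representation of $G$ placed at the marked point $z$, its weights are $\le\mu_z$, and $\mu_z$ occurs once.

**Theorem 2.** *Let $V$ have highest weight $\mu$. Let $b_i(\infty)=1$ for all $i$, and*
$$\operatorname{div}b=\mu-\sum_{j=1}^m\beta_jt_j,$$
*where the $\beta_j=\alpha_{i(j)}$ are simple roots and the $t_j$ are distinct unmarked points of $X-\infty$. Then the eigenspace of $b$ in $\Theta(V)$ has dimension one if*
$$\text{for each }j,\ \ b_{i(j)}\text{ has no term of order }-1\text{ at }t_j,\tag{3}$$
*and is zero otherwise.*

Here (3) is equivalent to the $b_i$ being splittings. Indeed, it says that the functions $C(b_i)$ have no poles, and their value at $\infty$ is $1$. For $X=\mathbf P^1$ we have $\sum\mu_z-\sum\beta_j=(p-1)\rho$, and (3) is the system of Bethe equations of the Gaudin model,
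$$\sum_z\frac{\langle\mu_z,\beta_j^\vee\rangle}{t_j-z}=\sum_{l\ne j}\frac{\langle\beta_l,\beta_j^\vee\rangle}{t_j-t_l}.$$

Suppose finally that $X$ and $\infty$ are defined over $\mathbf F_p$; the marked points may be any $k$-points. For $P\in\mathcal M(\mathbf F_p)$ the line $\mathcal L_P^{p-1}$ is canonically trivial. So $\psi\in\Theta(V)$ defines an automorphic form $P\mapsto f_\psi(P)\in\mathcal V_P^\vee$.

Let $y$ be a closed point whose geometric points $x_1,\dots,x_n$ are unmarked and different from $\infty$. Let $h_{\lambda,y}$ be the operator of summation over the rational modifications at $y$ of type $\le\lambda$. These operators span the spherical Hecke algebra at $y$.

**Theorem 3.** *Let $\psi\ne0$ have eigenvalue $b$. Then $f_\psi\ne0$, and*
$$h_{\lambda,y}f_\psi=\prod_{r=1}^nb_\lambda(x_r)^{-1}\cdot f_\psi.$$
*The product is viewed in $k$ through the $\mathbf F_p$-structure of $\bigotimes\Omega_{x_r}$. Moreover $f_\psi$ is of Steinberg type at $\infty$: its sum over the rational points of any fibre of $\mathcal M\to\mathcal M_j$ is zero.*

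## 2. The Frobenius direct image.

**Lemma 2.1.** *Every homomorphism of ind-groups $\sigma:G(A)\to GL(W)$, with $\dim W<\infty$, factors through some $G(A/J)$.*

**Proof.** Write $\sigma(x_\alpha(a))=\sum_n\sigma_n(a)$, where $\sigma_n$ raises weights by $n\alpha$. The sum is finite, and $\sigma_n$ is homogeneous of degree $n$. It is additive on the subspace where $\sigma_1,\dots,\sigma_{n-1}$ vanish. So $J_\alpha=\{a:\sigma(x_\alpha(a))=1\}$ is a subspace of finite codimension. Conjugation by $\alpha^\vee(\sqrt{1+sc})$ over $k[s]/s^r$, with $c\in A$ and $r$ large, shows that it is an ideal.

Put $J=\bigcap J_\alpha$ and $\Gamma=\ker(G(A)\to G(A/J))$. An element of the big cell congruent to $1$ modulo $J$ is a product of conjugates of elements $x_\alpha(a)$ with $a\equiv0$. So $\sigma$ is trivial on the formal group of $\Gamma$, hence locally constant on $\Gamma$.

We finish by an argument of Drinfeld (see [18]). Let $\gamma\in\Gamma(k)$. It lies in the big cell over $A[1/f]$, for some $f$ prime to $J$. Scaling the elements $a$ above, we join $\gamma$ to $1$ by an affine line in the congruence subgroup $\Gamma_f\subset G(A[1/f])$.

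By (a), $\Gamma_f$ is an étale $\Gamma$-torsor over a product of affine Grassmannians. The line maps into a product $Z$ of Schubert varieties. As $Z$ is normal, projective and rational, it is simply connected. So the locally constant torsor induced by $\sigma$ is trivial on $Z$. Following it along the line gives $\sigma(\gamma)=1$. ∎

A prime will denote the Frobenius twist over $k$, and $F:\mathcal M\to\mathcal M'$ the Frobenius morphism.

**Proposition 2.2.** *The sheaves $R^iF_*(\mathcal L^{p-1}\otimes\mathcal V^\vee)$ are locally free. After shrinking $J$, the bundle $\mathcal W=F_*(\mathcal L^{p-1}\otimes\mathcal V^\vee)$ is associated with a representation $W$ of $G(A'/J')$. For every representation $U$ of this group,*
$$\Theta(V\otimes F^*U)=\mathrm{Hom}_{G(A'/J')}(U,W).\tag{4}$$

**Proof.** The Frobenius direct image of $\mathcal O(p-1)$ on $\mathbf P^1$ is trivial. Factor $F$ through the relative Frobenius of $\mathcal M\to\mathcal M_j$. Flat base change shows that each coherent sheaf $R^iF_*$ is a pull-back from $\mathcal M_j'$, for every $j$. By (a) and (b), any two points are joined by a chain of fibres. So these sheaves have constant rank, and are locally free.

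For the same reason, $\mathcal W$ is trivial on every Bott–Samelson tower. By normality it is trivial on every Schubert variety, so on $Fl'$. It therefore comes from a representation of $G(A')$, to which Lemma 2.1 applies. The projection formula gives (4). ∎

In particular $\Theta(V)$ is the space of invariants of $W$, and the formation of $\mathcal W$ commutes with base change. The Hecke operators on (4) are natural in $U$. So they come from operators $H_\lambda(x)$ on $W$, commuting with $G(A'/J')$. Every eigenvalue on $W$ occurs on some $\Theta(V\otimes F^*U)$: take for $U$ the eigenspace.

## 3. Restriction to $B$-bundles.

*3.1. Moments.* Let $\mathcal T$ be the stack of $T$-bundles $L$ with $\deg\alpha(L)<-2g$ for all $\alpha>0$. Let $Y\to\mathcal T$ be the corresponding stack of $B$-bundles. The fibre $Y_L$ is an iterated torsor under the spaces $H^1(X,\alpha(L))$, $\alpha>0$. It is an affine space, contracted by $T$ to the split bundle $o$.

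The natural map $\pi:Y\to\mathcal M$ is smooth. Its relative tangent bundle $T_\pi$ is filtered by the spaces $H^0(X,\alpha(L)^{-1}(-\infty))$. Those with $\alpha$ simple are subbundles.

Let $\mathcal N_L$ be the Deligne pairing of the line bundles $\rho(L)$ and $\Omega$. On each component of $Y$,
$$\mathcal L^{-1}\simeq\omega_{Y/\mathcal T}\otimes\mathcal N.\tag{5}$$
Indeed, Serre duality for the negative root bundles identifies the squares of the two sides. So their ratio is a $2$-torsion bundle on $\mathcal T$. By (2), its pull-back under each map $x\mapsto L(-\lambda x)$ is trivial on $X-\infty$, hence on $X$. So it is trivial.

Let $Y[p]\subset Y$ be defined by the $p$-th powers of the equations of the split locus. Let $E$ be a vector bundle on $Y$, and $\psi$ a section of $\mathcal L^{p-1}\otimes E^\vee$ on $Y[p]$. Its *moments* are
$$m_L^\psi(\varphi)=C(\langle\psi,\varphi\rangle)(o)\in\mathcal N_L^{1-p},\qquad\varphi\in H^0(Y_L,E).$$
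This pairing is perfect on $Y_L[p]$. So giving $\psi$ amounts to giving an algebraic family of functionals which depend only on $\varphi|_{Y_L[p]}$.

The map $Y[p]\to\mathcal M\times_{\mathcal M'}\mathcal T'$ is a base change of the relative Frobenius of $\pi$, so it is faithfully flat. Hence sections of $\mathcal W$ over $\mathcal T'$ are determined by their moments. By Prop. 2.2, an element of $\Theta(V)$ is determined by its moments on any one component of $\mathcal T$.

*3.2. The Hecke operators as shifts.* Extension of the structure group gives maps $q:Y_{L(-\lambda x)}\to Y_L$. We also have $\mathcal N_{L(-\lambda x)}=\mathcal N_L\otimes\Omega_x^{-\langle\rho,\lambda\rangle}$.

**Proposition 3.1.** *One can scale (2) and (5) so that, for all $V$ and all $\psi\in\Theta(V)$,*
$$m_L^{H_\lambda(x)\psi}(\varphi)=m^\psi_{L(-\lambda x)}(q^*\varphi),\qquad m^\psi_L(\varphi)=m^\psi_{L(-\lambda\infty)}(q^*\varphi).\tag{6}$$

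**Proof.** For $x=\infty$, a fibre of $q$ is the Bruhat cell of the translation $\lambda$. A reduced word presents it as a tower of affine lines. Each line is a fibre of some $\mathcal M\to\mathcal M_j$, with the preceding point $a$ of the tower removed. On this fibre $\mathcal L^{-1}\simeq\omega(a)$. By (1), $C$ sends a section of $\mathcal L^{p-1}$ to its value at $a$.

So the second identity holds up to a nonzero constant, which depends only on $\lambda$ and the component of $L$. This computation applies to all sections of $\mathcal L^{p-1}$ on $Fl$, so by transitivity the constants form a cocycle. They are removed by scaling (5) on each component.

For $x\neq\infty$, a fibre of $q$ is the open cell of $Gr^\lambda_x(P)$. The isomorphism (2) and the one deduced from (5) differ by a unit, which is constant because $A^\times=k^\times$. Transitivity of $C$ gives the first identity up to a constant. Letting $x$ tend to $\infty$, we see that this constant is the value of $H_\lambda(\infty)$. So it is the same on all components, and is removed by scaling (2). ∎

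The shifts $L\mapsto L(-\lambda x)$ commute and are additive in $\lambda$. So Theorem 1 (i) follows.

Let $\nu$ be a weight-valued divisor on $X-\infty$. We shall take for $E$ either $E_\nu=\mathcal V\otimes\nu(L)^p$ or $E_\nu\otimes T_\pi$. In the second case, $q^*$ is defined by the natural map $q^*T_\pi\to T_\pi$, which is the identity away from $x$. We call a section $\psi$ on $Y[p]$ an *eigensection* for $b$ if, for all $\lambda$ and almost all $x$,
$$m^\psi_{L(-\lambda x)}(q^*\varphi)=b_\lambda(x)^{-1}m^\psi_L(\varphi).\tag{7}$$

Apply (6) to the identity of $W$, viewed in $\Theta(V\otimes F^*W)$. We find that a vector of $W$ with eigenvalue $b$, on which $T(A'/J')$ acts by $\nu$, gives an eigensection with $E=E_\nu$.

*3.3. Bethe sections.* A *datum* consists of $V$ of highest weight $\mu$, a divisor $\nu$, and a system $b$, regular and nonzero at $\infty$, with
$$\delta:=\operatorname{div}b=\mu-\sum_{j=1}^m\beta_jt_j+p\nu.$$
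Here $\beta_j,t_j$ are as in Theorem 2, and $\nu$ vanishes at the $t_j$. We allow $m=0$.

For any $b$, the Deligne pairing with $b$ gives an isomorphism $\theta:\delta(L)\to\mathcal N_L^{1-p}$, which satisfies
$$\theta(L(-\lambda x))=b_\lambda(x)^{-1}\theta(L).\tag{8}$$

Fix a coordinate $u_j$ at $t_j$. Let $Q(L,\varepsilon)\in Y_L$ be the split bundle modified at each $t_j$ by $x_{\beta_j}(\varepsilon_j/u_j)$, where $\varepsilon_j\in\beta_j(L_{t_j})$ and $\varepsilon_j^2=0$. This family lies in $Y[p]$. It is split at the marked points, so on it $\mathcal V$ has a projection $v^*$ onto its highest line $\mu(L)$.

The *Bethe section* $\psi_b$, with $E=E_\nu$, is defined by
$$m_L(\varphi)=\theta\Big(\text{coefficient of }\varepsilon_1\cdots\varepsilon_m\text{ in }v^*\varphi(Q(L,\varepsilon))\Big).$$
By (8), it is an eigensection for $b$.

*3.4. Uniqueness.* Call $\varphi$ *abelian* if it is a vector of the line $(\mu+p\nu)(L)$ times a polynomial on $\bigoplus_iH^1(\alpha_i(L))$.

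**Proposition 3.2.** *(i) If there is a nonzero eigensection for $b$ with $E=E_\nu$, then $\operatorname{div}b\le\kappa+p\nu$ for some weight $\kappa$ of $V$.*

*(ii) For a datum, every eigensection with $E=E_\nu$ is a multiple of $\psi_b$.*

*(iii) For a datum, let $\psi$ be an eigensection with $E=E_\nu\otimes T_\pi$. There are constants $e_1,\dots,e_m$ such that, for $\varphi$ abelian, $\alpha$ simple and $\xi\in H^0(\alpha(L)^{-1}(-\infty))$,*
$$m^\psi_L(\varphi\otimes\xi)=\sum_{j:\,\beta_j=\alpha}e_j\,\theta\Big(\xi(t_j)\cdot\text{coefficient of }\prod_{l\ne j}\varepsilon_l\text{ in }\varphi(Q(L,\varepsilon))\Big).$$
*If all $e_j$ vanish, then $\psi=0$.*

**Proof.** Let $\Sigma$ be a large finite subset of $X$, and $R$ the semilocal ring of $\Sigma$. Fix $L$, and put
$$\Phi=\varinjlim H^0(Y_{L(-D)},E),$$
where $D$ runs over the divisors outside $\Sigma$ with dominant cocharacters as coefficients. By (7), the moments define a functional $M$ on $\Phi$.

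An element $a\in T(R)$ gives isomorphisms between the bundles $L(-D)$, so it acts on $\Phi$. It multiplies $M$ by a scalar which depends only on $a$ and $b$. Comparison with (8) shows that this scalar is $\delta(a)=\prod_x\delta_x(a(x))$.

Filter $E$ by line bundles, and the functions on the iterated torsor $Y_L$ by their degrees, ordered lexicographically. This gives a well-ordered $T(R)$-stable filtration of $\Phi$. Its graded pieces are sums of quotients of spaces $R^{\otimes r}$, the tensor product being over $k$. On such a space, $a$ acts as multiplication by
$$(\kappa+p\nu)(a)\cdot\gamma_1(a)^{-1}\otimes\dots\otimes\gamma_r(a)^{-1},$$
with $\kappa$ a weight of $V$ and the $\gamma_l$ positive roots.

If $M\ne0$, it induces a nonzero eigenfunctional on the first step where it does not vanish. So these elements, minus $\delta(a)$, generate a proper ideal $I\subset R^{\otimes r}$. Let $(x_1,\dots,x_r)$ be a zero of $I$ over some field. Take $a=\lambda(u-c)$, with $\lambda$ regular dominant, $u\in R$ and $c\in k$ general. Then
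$$\prod_l(u(x_l)-c)^{\langle\gamma_l,\lambda\rangle}=\prod_{x\in\Sigma}(u(x)-c)^{\langle(\kappa+p\nu-\delta)_x,\lambda\rangle}.$$
So the $x_l$ lie in $\Sigma$, and $\delta=\kappa+p\nu-\sum\gamma_lx_l$. This proves (i).

For a datum, this equality forces $\kappa=\mu$, and the $(\gamma_l,x_l)$ are a permutation of the $(\beta_j,t_j)$. The corresponding graded pieces are spanned by abelian $\varphi$, tensored in case (iii) with sections $\xi$ for simple roots. So $M$ is determined by its values on these elements, which span a $T(R)$-stable subspace.

The zeros of $I$ are reduced, because the $t_j$ are distinct and the derivatives of the $\beta_j(a)$ at the $t_j$ can be chosen freely. So on this subspace $M$ is a combination of the evaluations of the factors at $t_1,\dots,t_m$, in some order. By symmetry in the polynomial factors, one constant remains in case (ii), and $m$ constants in case (iii).

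Finally, any two $L$ have a common modification $L(-D)$. By (7) and (8), the constants do not depend on $L$. ∎

## 4. The eigenvalues are splittings.

**Proposition 4.1.** *If $b$ is the eigenvalue of a nonzero $\psi\in\Theta(V)$, then $C(b_i)=1$ for all $i$.*

**Proof.** Put $\alpha=\alpha_i$. We add to $Y_L$ a divisor fibred over the curve, and apply (1) to it.

Choose $L^+$, and a $T$-homogeneous $\varphi$ with $m^\psi_{L^+}(\varphi)\ne0$. Let $x_0$ be a general point, and put $L=L^+(-\lambda x_0)$, with $\lambda$ fixed and very dominant. We write $\varphi$ also for its pull-backs. By (6), $m^\psi_L(\varphi)\neq0$. The function $C(\langle\psi,\varphi\rangle)$ on $Y_L$ is homogeneous and nonzero at $o$. So it is the constant $m^\psi_L(\varphi)$.

*The divisor.* A bundle for the minimal parabolic subgroup of $\alpha$ has an associated rank two bundle $\mathcal E$, of highest weight $\varpi_i$. A point of $Y_L$ is such a bundle, whose line bundles for the $\varpi_l$, $l\ne i$, are those of $L$, with a nowhere vanishing map $s:\varpi_i(L)\to\mathcal E$.

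As in Laumon's compactification ([19]), allow $s$ one simple zero $x\neq\infty$. We get an algebraic space $\bar Y_L\to\mathcal M$. It is smooth: its deformation complex is a generically surjective map of two vector bundles on $X$, and so has no $H^2$. Saturating $s$ identifies the boundary with the smooth divisor
$$D=\{(x,Q):x\in X-\infty,\ Q\in Y_{L(\alpha^\vee x)}\}.$$

*A chart.* Let $u$ be a coordinate centred at $x_0$. Near $(x_0,o)$, trivialize $Q$ on the formal disc at $x$, and modify it by $x_{-\alpha}(\varepsilon/(u-u(x)))$. Then $s$ becomes $(u-u(x),-\varepsilon)$. So $(x,Q,\varepsilon)$ is an étale chart of $\bar Y_L$ near this point, in which $D$ has equation $\varepsilon=0$.

For $\varepsilon\ne0$, with $w=u-u(x)$, we have
$$\begin{pmatrix}1&0\\ \varepsilon/w&1\end{pmatrix}=\begin{pmatrix}w/\varepsilon&1\\0&\varepsilon/w\end{pmatrix}\begin{pmatrix}0&-1\\1&w/\varepsilon\end{pmatrix}.$$
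So the resulting point of $Y_L$ is a $B$-modification of $Q$ at $x$. On the subscheme $u(x)^p=0$, this modification has a pole at $x_0$ whose order is bounded independently of $\lambda$ and $x_0$. As $\lambda$ is very dominant, this point and $Q$ then have the same image in $Y_{L^+}$. Therefore, on $u(x)^p=0$, the section $\varphi$ is independent of $\varepsilon$ and extends across $D$.

*The line bundle.* The isomorphism (5) extends to $\mathcal L^{-1}\simeq\omega_{\bar Y_L}(nD)\otimes\mathcal N_L$ for some integer $n$. On the other hand, (5) for $L(\alpha^\vee x)$ gives
$$\mathcal L^{-1}|_D\simeq\omega_{D/X}\otimes\Omega_x\otimes\mathcal N_L=\omega_D\otimes\mathcal N_L.$$
The torus acts nontrivially on the normal coordinate $\varepsilon$ at $(x_0,o)$. So $n=1$. The two isomorphisms on $D$ differ by a unit. Letting $L$ vary, we see that it is a constant depending only on the component of $L$.

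*Conclusion.* Since $C$ is linear over $u(x)^p$, we may apply (1) modulo $u(x)^p$. This gives
$$m^\psi_L(\varphi)=c\cdot C\big(x\mapsto m^\psi_{L(\alpha^\vee x)}(\varphi)\big)(x_0),$$
with $c\neq0$ independent of $x_0$.

Write $\alpha^\vee$ as a difference of dominant cocharacters, and apply (6) over $u(x)^p=0$. We get $m^\psi_{L(\alpha^\vee x)}(\varphi)=b_i(x)\,m^\psi_L(\varphi)$. So $C(b_i)$ is the constant $1/c$. Its value at $\infty$ is $b_i(\infty)=1$. ∎

## 5. Construction of the eigenfunctions.

*5.1. Descent.* The bundle $\mathcal L^{p-1}\otimes E_\nu^\vee$ is a pull-back from $\mathcal M$ times a $p$-th power. So it has a connection $\nabla$ along the fibres of $\pi$, which acts on its sections over $Y[p]$. By Cartier descent and Prop. 2.2, the kernel of $\nabla$ is the space of sections of $\mathcal W\otimes\nu(L')^{-1}$ on $\mathcal T'$.

**Proposition 5.1.** *Suppose that a datum satisfies $\nabla\psi_b=0$. Then $W$ contains a nonzero vector with eigenvalue $\hat b_i=b_i/C(b_i)$, on which $T(A'/J')$ acts by a character $\hat\nu$ such that*
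$$\operatorname{div}\hat b=\mu-\sum\beta_jt_j+p\hat\nu.$$

**Proof.** Let $s$ be the section on $\mathcal T'$ defined by $\psi_b$. By (6) and (7),
$$H_\lambda(x)\,s(L(-\lambda x))=b_\lambda(x)^{-1}s(L).$$

Choose a complete flag of $W$ stable under the Hecke operators and $T(A'/J')$. It induces a filtration of $\mathcal W$ on $\mathcal T'$. Take the first step containing $s$, and let $\hat b$, $\hat\nu$ be the eigenvalues on its top quotient. As the operators commute, these are also the eigenvalues of a vector of $W$.

The image $\bar s$ of $s$ is a nonzero section of $(\hat\nu-\nu)(L')$. This bundle is numerically trivial on each component, so $\bar s$ has no zeros on a component where it is nonzero. Now
$$\hat b_\lambda(x)/b_\lambda(x)=\bar s(L(-\lambda x))/\bar s(L).$$
The right side is the Frobenius pull-back of a function with divisor $\langle\hat\nu-\nu,\lambda\rangle$. This gives $\operatorname{div}\hat b$, and shows that $\hat b_i/b_i$ is a $p$-th power. By Prop. 4.1, $1=C(\hat b_i)=(\hat b_i/b_i)\,C(b_i)$. ∎

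*5.2. The Bethe equations.*

**Proposition 5.2.** *If a datum satisfies (3), then $\nabla\psi_b=0$.*

**Proof.** The map $q$ is an open part of the base change, along $\pi$, of the Hecke correspondence. So the Cartier operator along its fibres commutes with the connection along $\pi$. Relation (7) says that this operator multiplies $\psi_b$ by $b_\lambda(x)^{-1}$. Hence $\nabla\psi_b$ is an eigensection with $E=E_\nu\otimes T_\pi$.

By Prop. 3.2 (iii), we have to show that its constants $e_j$ vanish. Fix $j$, and drop it from the notation: $t$, $\beta=\alpha_i$, $u$, $\varepsilon$, $e$.

*Comparison of two data.* Let $\tilde b$ belong to another datum, whose only Bethe root is $(\beta,t)$, and let $\tilde e$ be its constant. We claim that, with a fixed sign,
$$e-\tilde e=\pm\,\partial_u\log(b_i/\tilde b_i)(t).\tag{9}$$

Let $\Sigma\subset X-\infty$ contain the points occurring in both data. Consider the variety of $T$-bundles in a very negative component, trivialized at the points of $\Sigma$, and let $Z$ be an affine open subset of it. The family $Q(L,\varepsilon_1,\dots,\varepsilon_m)$ is a closed subscheme of $Y_Z=Y\times_{\mathcal T}Z$.

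Let $\eta$ be the vector field on $Z$ which modifies $L$ at $t$ by $\beta^\vee/u$. Choose, over $Z$, a section $\xi\in H^0(\beta(L)^{-1}(-\infty))$ equal to $1$ at $t$ and vanishing on the rest of $\Sigma$. Let $\mathsf e,\mathsf h,\mathsf f$ be the $sl_2$-triple of $\beta$. For $s^2=\varepsilon^2=0$,
$$(1+s\xi\mathsf f)(1+\varepsilon\mathsf e/u)=(1-s\varepsilon\xi\mathsf h/u)(1+\varepsilon\mathsf e/u)(1+s\xi\mathsf f).$$
At the other points of $\Sigma$, the transformation $1+s\xi\mathsf f$ is regular on the modified bundle, and at the marked points it is the identity.

So the vector field $\pm\varepsilon\eta$ on our family is tangent to the fibres over $\mathcal M$. Its image in $T_\pi$ is $\xi$, and it preserves the trivialization of $E_\nu$. Extend it to a vector field $\zeta$ on $Y_Z$, tangent to the fibres over $\mathcal M$, with image $\xi$.

Choose an abelian $\varphi$ which restricts on the family to $\prod_{l\ne j}\varepsilon_l$ times a constant highest vector. Then $\nabla_\zeta\varphi$ vanishes on the family. Moreover $\langle\psi_b,\varphi\rangle=\theta\Delta$, where $\Delta$ is the section whose moments are the derivative in $\varepsilon$ at the origin. By the Leibniz rule, $e\theta$ is the moment of $\nabla_\zeta(\theta\Delta)$ against the function $1$.

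The same holds for $\tilde e\tilde\theta$, with the same $\zeta$ and $\Delta$. Write $\theta=r\tilde\theta$, with $r$ a function on $Z$. The Leibniz rule now gives $e-\tilde e=\pm\eta(r)/r$. By (8), $r(L(\beta^\vee x))=(b_i/\tilde b_i)(x)\,r(L)$ for $x$ near $t$. This proves (9).

*Determination of the constant.* Data with the single root $(\beta,t)$ exist with any prescribed value of the right side of (9). Indeed, choose the $\tilde b_l$ with the required expansions at $t$ and $\infty$. At each other point, write $\operatorname{div}\tilde b$ as a dominant weight plus a multiple of $p$.

So we may assume that $\tilde e=0$, that is, $\nabla\psi_{\tilde b}=0$. Prop. 5.1 gives an eigenvector with eigenvalue $\hat b$ and weight $\hat\nu$. The reflection $s_i$ carries it to an eigenvector of weight $s_i\hat\nu$. By Prop. 3.2 (i), at the point $t$,
$$-\beta+p\hat\nu_t\le p\,s_i\hat\nu_t .$$
So $p\langle\hat\nu_t,\beta^\vee\rangle\le1$, and hence $\langle\hat\nu_t,\beta^\vee\rangle\le0$.

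Therefore $C(\tilde b_i)=\tilde b_i/\hat b_i$ is regular at $t$. This means that $\tilde b_i$ has no term of order $-1$ there. Neither has $b_i$, and both have a double pole at $t$. So (9) gives $e=0$. ∎

*5.3. Proof of Theorem 1 (ii).* Necessity is Prop. 4.1. Conversely, let the $b_i$ be splittings. Write $\operatorname{div}b=\mu+p\nu$ with each $\mu_z$ dominant, and take $V$ of highest weight $\mu$. This is a datum with $m=0$. By Props. 5.2 and 5.1, $b$ is an eigenvalue on $W$, so on some $\Theta(V\otimes F^*U)$. ∎

*5.4. Proof of Theorem 2.* The eigenspace has dimension at most one by Prop. 3.2 (ii). If (3) fails, it is zero by Prop. 4.1.

Suppose that (3) holds. By Props. 5.2 and 5.1, the eigenspace $U\subset W$ of $b$ is a nonzero $G(A'/J')$-module. By Prop. 3.2 (i), each of its weights satisfies $-p\nu\le\sum\beta_jt_j$.

If some $\nu_x$ were nonzero, we could use the Weyl group to make $-\nu_x$ dominant. But for $p>2$, a nonzero dominant weight multiplied by $p$ is neither $\le0$ nor $\le$ a simple root. So all the weights of $U$ vanish. The root subgroups then act trivially on $U$, and $U\subset\Theta(V)$. ∎

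## 6. Automorphic forms.

We prove Theorem 3. Choose (2) and (5) over $\mathbf F_p$. The constants in the proof of Prop. 3.1 are then $(p-1)$-st powers of elements of $\mathbf F_p^\times$. So no rescaling is needed.

*The eigenvalues.* We use Fulton's trace formula ([14]). For a $p$-linear endomorphism of a coherent sheaf on a projective scheme over $\mathbf F_p$, the sum of its traces on the fibres at rational points equals its alternating trace on cohomology.

Let $Z$ be the variety of modifications of $P$ at $y$ of type $\le\lambda$. Over $k$ it is a product of $n$ Schubert varieties, of even dimension. By (b), (2) extends to $Z$, so $\omega_Z$ is invertible. Its cohomology is a line, in top degree.

For a section $s$ of $\omega_Z^{1-p}$ defined over $\mathbf F_p$, apply the formula to $a\mapsto sa^p$ on $\omega_Z$. By Serre duality, its trace in top degree is $C(s)$. So
$$\sum_{z\in Z(\mathbf F_p)}s(z)=C(s).$$
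By linearity this holds for all sections over $k$. Applied to $\psi|_Z$, it says that $h_{\lambda,y}f_\psi$ is the form attached to $H_\lambda(x_1)\cdots H_\lambda(x_n)\psi$.

*The condition at $\infty$.* The values of a section of $\mathcal O(p-1)$ have sum zero over $\mathbf P^1(\mathbf F_p)$.

*Nonvanishing.* We have $m^\psi_L\ne0$ for some $L$. By (7), we may replace $L$ by a modification $L(-D)$ which is defined over $\mathbf F_p$. Choose homogeneous coordinates $a_l$ on $Y_L$ over $\mathbf F_p$, and equivariant trivializations of $\mathcal L$ and $\mathcal V$. The components of $\psi$ are then homogeneous polynomials, for a grading in which the $a_l$ have positive degrees.

If $f_\psi=0$, they lie in the ideal $(a_l^p-a_l)$. Being homogeneous, they lie in its initial ideal $(a_l^p)$. So $m^\psi_L=0$, a contradiction. ∎

## Remarks.

1. Let $f_i$ be the negative Chevalley generators of the Langlands dual Lie algebra. In a local coordinate, a system $b$ defines the oper $\partial+\sum b_if_i$ over the function field of $X$. Its $p$-curvature is nilpotent, with components $-C(b_i)$ along the $f_i$. So the eigenvalues of Theorem 1 give opers with regular nilpotent $p$-curvature. They play the part of the opers with real monodromy in [11]. For $G=SL_2$, the Bethe roots are the supersingular points of [6].

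2. Theorem 1 describes the whole spectrum as $V$ varies. For a given $V$, we have decided whether $b$ occurs only when $\operatorname{div}b$ is as in Theorem 2; colliding Bethe roots are not treated. Theorem 3 concerns the prime field, and we do not claim that every automorphic form comes from a theta function.
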